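\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Main}{The Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{remark}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Knc}{K^{-\infty}}
\newcommand{\Lnc}{L^{-\infty}}
\newcommand{\hlf}{h^{\mathit{lf}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\tr}{tr}
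\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[The bounded Borel conjecture]{The bounded Borel conjecture for all spaces of bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the coarse assembly maps in bounded algebraic $K$-theory and $L$-theory are equivalences for every metric space of bounded geometry, with coefficients in any additive category. This was known under geometric constraints such as finite decomposition complexity, and the analogous statement for Roe $C^*$-algebras is false. It follows that uniformly contractible manifolds of bounded geometry are boundedly rigid in dimensions five and higher, and that $K$-theory with fibred control is a coarse homology theory of the base computed by Rips complexes. The proof transfers a class to a flow space of step paths. A probabilistic argument shows that this flow space can always be decomposed into bounded pieces in two steps, whatever the geometry of the original space.
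\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our aim is to compute the bounded $K$-theory of Pedersen and Weibel \cite{PW}, and its $L$-theoretic companion, for every metric space of bounded geometry. The spectra involved are displayed in Figure \ref{Fig}.

\begin{figure}[h!]
\[
\xymatrix@C=7mm{
&& E(\cO^{\nu}) \ar[d] \ar@{..>}[r]^-{\tr} & E(\B(Y)) \ar@{..>}[dl]^-{\pr} \\
\colim_e \hlf (P_e X; E(\cA)) \ar[r]^-{A_X} & E(\cC(X,\cA)) \ar[r] & E(\cO)
}
\]
\caption{The coarse assembly map and, for $E=\Knc$, the transfer.}
\label{Fig}
\end{figure}

In the whole paper $X$ is a metric space of \textit{bounded geometry}: for each $r$, the number of points in a ball of radius $r$ is uniformly bounded. The letter $E$ stands either for nonconnective $K$-theory $\Knc$ or for ultimate lower quadratic $L$-theory $\Lnc$. The coefficients $\cA$ form a small additive category, with an involution when $E=\Lnc$.

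The middle of the bottom row is the $E$-theory of the category of geometric modules over $X$ and bounded morphisms. On the left is the locally finite homology of the Rips complexes $P_eX$. The map $A_X$ is the \textit{coarse assembly map}, and the assertion that it is an equivalence is known as the \textit{bounded Borel conjecture}.

\begin{Main}
For every metric space $X$ of bounded geometry and every $\cA$, the coarse assembly map $A_X$ is a weak equivalence, both in $K$-theory and in $L$-theory.
\end{Main}

The map $A_X$ is the non-equivariant input in Carlsson's approach to the $K$-theory of group rings \cite{C1}. Carlsson and Goldfarb developed bounded $G$-theory with fibred control \cite{CG2} in order to extend that approach to surjectivity questions, and their program \cite{CG3} again begins with a coarse assembly map. The conjecture was proved for spaces with suitable compactifications by Carlsson and Pedersen \cite{CP}, and under finite asymptotic dimension by Bartels \cite{Ba} and by Carlsson and Goldfarb \cite{CG1}. The case of finite decomposition complexity is due to Guentner, Tessera and Yu \cite{GTY} and Ramras, Tessera and Yu \cite{RTY}; see \cite{BEKW,Bu} for axiomatic versions. Finite decomposition complexity implies Property A, so it excludes all spaces containing expanders.

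There were reasons to expect that some such constraint is needed. The analytic version of $A_X$ fails to be surjective for certain expanders \cite{HLS}, and recent preprints \cite{O1} give spaces of bounded geometry for which it is not rationally injective, even for the maximal completion. The Main Theorem says that none of this happens in algebra. Its geometric consequence is that uniformly contractible manifolds of bounded geometry and dimension at least five are boundedly rigid (Corollary \ref{C:rigid}). Without bounded geometry such rigidity fails \cite{DFW}.

The bottom row of the figure is a homotopy fibration, so we have to show that the \textit{obstruction category} $\cO$ has trivial $E$-theory. We do not decompose $X$. We tensor the module at each point $x$ with the chains on a contractible space of paths issuing from $x$. This does not change the class in $E(\cO)$, but the result is controlled over a graph $Y$ which approximates the space of all bi-infinite paths of bounded speed with its shift flow. The main new result, Theorem \ref{T:decomp}, is that $Y$ can be decomposed in two steps. Bounded geometry enters through a count in Lemma \ref{L:weights}: there are only exponentially many combinatorial paths of length $L$ from a given point, whereas a random choice of centers fails for any one of them with superexponentially small probability.

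Several ideas are borrowed. Transferring to a flow space is the method of Farrell and Jones \cite{FJ}, as developed in \cite{BLR,BL,We,BKW}. The $L$-theory transfer over a space of unordered pairs is due to Bartels and L\"uck \cite{BL}. Clustering with exponentially distributed weights is taken from Miller, Peng and Xu \cite{MPX}, and random decompositions were combined with the local lemma in \cite{KL}. The passage from a sparse set of markers to a decomposition follows the treatment of $\Z$-actions in \cite{GWY}. The expectation that long paths in a graph of bounded degree carry little homology was suggested by the work on the Bass conjecture in \cite{O2}, although no result from there is used. The flow spaces in the works just cited are finite-dimensional and come from nonpositive curvature. Ours is infinite-dimensional and exists for every $X$.

\section{Elements of controlled algebra}

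We first recall the obstruction category and list the facts about it that we quote. Then we add a second kind of control, measured in an auxiliary graph.

\subsection{Basic definitions}

Rounding distances up does not change the coarse type of $X$, so we assume that the metric $d$ is integer-valued.

\begin{Not}
For a subset $S$ of a metric space, $S[r]$ is the set of points within distance $r$ of $S$. We write $t_+=\max\{t,0\}$.
\end{Not}

A \textit{geometric module} over a locally compact space assigns an object of $\cA$ to each point and has locally finite support. Morphisms are row and column finite matrices. The category $\cC(X,\cA)$ consists of the geometric modules over $X$ and the \textit{bounded} morphisms, those whose $(y,x)$-entries vanish when $d(x,y)$ exceeds some number.

The Rips complex $P_eX$ has a simplex for each nonempty subset of $X$ of diameter at most $e$. We fix an enumeration of $X$, and for $z\in P_eX$ we let $v(z)$ be the first vertex of the smallest simplex containing $z$.

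\begin{Def}
An object of the \textit{obstruction category} $\cO=\cO(X,\cA)$ is a geometric module over $P_eX\times[0,1)$ for some $e$. A morphism is required to be bounded when measured in $X$ by means of $v$, and to be \textit{continuously controlled}. The latter means that every neighborhood $U$ of a point $(z,1)$ in $P_eX\times[0,1]$ contains a neighborhood $U'$ of that point such that there are no nonzero entries between $U'$ and the complement of $U$.
\end{Def}

Let $M_x$ be the part of an object $M$ lying over $v^{-1}(x)$. Continuous control is a local condition and Rips complexes are locally finite, so
\begin{equation}\label{E:hom}
\Hom_{\cO}(M,N)=\colim_r \prod_{d(x,y)\le r}\Hom_{\cO}(M_x,N_y).
\end{equation}
We write $f=(f_{yx})$ accordingly.

\begin{Thm}\label{T:facts}
The following facts are known.
\begin{enumerate}
\item The bottom row of Figure \textup{\ref{Fig}} is a homotopy fibration. In particular, $E(\cO(B,\cA))$ is contractible when $B$ is finite.
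\item $E$ commutes with filtered colimits, is unchanged by idempotent completion, and takes Karoubi filtrations to homotopy fibrations. If $K_i(\cD)=0$ for all $i\le 0$, then $\Lnc_*(\cD)=L^h_*(\cD)$.
\item $\Knc$ commutes with infinite products of additive categories. So does $\Lnc$, provided all factors have contractible $K$-theory.
\item $\Knc$ extends to small dg categories. The extension is Morita invariant, commutes with filtered colimits, and takes Verdier quotient sequences to homotopy fibrations. Functors related by a natural homotopy equivalence induce the same map on $K$-groups. The dg category $\Ch(\cD)$ of bounded complexes in an additive category $\cD$ has the same $K$-theory as $\cD$.
\end{enumerate}
\end{Thm}

\begin{proof}
For (1) see \cite{CP,Ws,BR} and \cite[section 7]{RTY}. For (2) see \cite{CaP,CP,Ra2}, and for (3) see \cite{C2,Wi}. Part (4) is in \cite{Sch}.
\end{proof}

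\subsection{Control over graphs}

\begin{Def}
A \textit{graph over $X$} is a graph $Y$ with a function $p\colon Y\to X$ on its vertices such that each fibre of $p$ is a finite union of cliques. We use the path metric on $Y$, which may take the value $\infty$. A subset of $Y$ is regarded as an induced subgraph, and so it is again a graph over $X$.

A graph $U$ over $X$ is \textit{scattered} if the images $p(U_\alpha)$ of its connected components have uniformly bounded diameters.
\end{Def}

\begin{Def}
An object $M$ of $\cO$ is \textit{labelled} over $Y$ if each of its values $M_{(z,t)}$ is given as a finite direct sum of objects, called \textit{cells}, and each cell has a \textit{label} $y\in Y$. We require that the distances $d(v(z),p(y))$ be bounded over all cells of $M$. A morphism of labelled objects has \textit{propagation} at most $r$ if it has no nonzero entries between cells whose labels are more than $r$ apart in $Y$.
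\end{Def}

Let $\cO[U]$ be the category of objects labelled over $U$ and those morphisms of $\cO$ which have no nonzero entries between different components of $U$.

\begin{Lem}\label{L:scattered}
If $U$ is scattered then $E(\cO[U])$ is contractible.
\end{Lem}

\begin{proof}
The sets $B_\alpha=p(U_\alpha)$ are uniformly bounded. They form a locally finite family because of the condition on the fibres of $p$. Splitting objects according to the components therefore gives an equivalence
\[
\cO[U]\simeq\colim_r\prod_\alpha\cO(B_\alpha[r],\cA).
\]
Apply parts (1)--(3) of Theorem \ref{T:facts}.
\end{proof}

We will use complexes in $K$-theory and single objects in $L$-theory. To treat the two cases together, let $\cD^\flat=\Ch(\cD)$ when $E=\Knc$, and $\cD^\flat=\cD$ when $E=\Lnc$. In a complex of labelled objects, a cell is a \textit{face} of another if it can be reached from it through a finite sequence of nonzero entries of the differential.

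\begin{Def}
Let $Y=(Y_\iota)$ be a family of graphs over $X$. When $E=\Knc$, let $\B(Y)$ be the following dg category. An object is a family of bounded complexes $C_\iota$ of objects labelled over $Y_\iota$, such that the distance from the label of a cell to the labels of all its faces is bounded independently of the cell and of $\iota$. A morphism is a family of graded maps whose propagation is bounded independently of $\iota$.

When $E=\Lnc$, let $\B(Y)$ be the additive subcategory of families concentrated in degree $0$. The involution preserves cells and labels.

In both cases $\pr_\iota\colon\B(Y)\to\cO^\flat$ selects one member of the family and forgets the labels.
\end{Def}

No other uniformity in $\iota$ is assumed. In particular, the lengths of the complexes $C_\iota$ may be unbounded. The dg category $\B(Y)$ is closed under shifts and mapping cones, since a sequence of nonzero entries in the cone of $f$ passes through $f$ at most once.

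\subsection{Excision}

An \textit{ideal} of $Y$ is a nonempty collection $\cV$ of subsets of $\bigsqcup Y_\iota$ closed under subsets, finite unions, and the enlargements $V\mapsto V[1]$. Ideals form a distributive lattice, with $\cV\vee\cW=\{V\cup W \mid V\in\cV,\ W\in\cW\}$. Let $\B(Y)_{\cV}$ be the full subcategory on the objects whose set of labels belongs to $\cV$.

\begin{Prop}\label{P:exc}
Let $\cV_1,\dots,\cV_k$ be ideals, and put $\cV_I=\bigcap_{i\in I}\cV_i$ for nonempty $I\subset\{1,\dots,k\}$. The inclusions induce a weak equivalence
\[
\hocolim_I E(\B(Y)_{\cV_I})\simeq E(\B(Y)_{\cV_1\vee\dots\vee\cV_k}).
\]
\end{Prop}

\begin{proof}
By induction and distributivity it is enough to treat two ideals $\cV$ and $\cW$. By Theorem \ref{T:facts} it then suffices to see that
\[
\B(Y)_{\cV}/\B(Y)_{\cV\cap\cW}\longrightarrow\B(Y)_{\cV\vee\cW}/\B(Y)_{\cW}
\]
is an equivalence. The quotients are Verdier quotients of homotopy categories in $K$-theory. In $L$-theory they are Karoubi quotients, for the filtrations which split an object according to its labels.

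For an object $C$ and a set $V$, let $C\langle V\rangle$ be the subcomplex spanned by the cells labelled in $V$ and their faces. It is a degreewise summand, with labels in some $V[r]$. If $C$ has labels in $V\cup W$, then $C/C\langle V\rangle$ has labels in $W$. This gives essential surjectivity.

Suppose $C$ has labels in $V\in\cV$ and $C'$ has labels in $W\in\cW$. A chain map $C\to C'$ of propagation $r$ factors through $C'\langle V[r]\rangle$, which lies in $\B(Y)_{\cV\cap\cW}$. This factorization property is the standard criterion for the displayed functor to be fully faithful; for Verdier quotients see \cite[section 10.2]{KS}.
\end{proof}

\section{Decomposition in two steps}

\subsection{Decomposable graphs}

\begin{Def}
A graph $W$ over $X$ is \textit{$(N,s)$-colored} if it is a union of $N$ subsets whose $s$-enlargements in $W$ are scattered. A graph $Y$ over $X$ is \textit{$(k,j;N,s)$-decomposable} if $Y=V_1\cup\dots\cup V_k$ and each induced subgraph $W_i=V_i[j]$, with its own path metric, is $(N,s)$-colored.
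\end{Def}

By a \textit{map} of graphs over $X$ we mean a function which does not increase distances and commutes with $p$ up to a bounded error. If the target of a map is scattered or $(N,s)$-colored, then so is the source, by taking preimages.

The next construction is needed only in $L$-theory. Fix a number $b$, and let $Y^{(2)}$ be the set of unordered pairs $\{y_1,y_2\}$ with $d(p(y_1),p(y_2))\le b$, where $y_1=y_2$ is allowed. Two pairs are adjacent if they can be ordered so that corresponding members are equal or adjacent. Applying $p$ to a chosen member makes $Y^{(2)}$ a graph over $X$.

\begin{Lem}\label{L:pairs}
Let $j,s\ge1$. If $Y$ is $(k,5j;N,5s)$-decomposable then $Y^{(2)}$ is $(2k,j;2N,s)$-decomposable, for every $b$.
\end{Lem}

\begin{proof}
Let $V$ be a subset of any graph over $X$ and let $n\ge1$. Let $V'$ consist of the pairs with both members in $V[4n]$, and let $V''$ consist of the pairs with one member in $V$ and the other outside $V[4n]$. Every pair with a member in $V$ lies in $V'\cup V''$. We have $V'[n]\subset V[5n]^{(2)}$. A pair in $V''[n]$ has one member in $V[n]$ and the other outside $V[3n]$, and selecting the first is a map $V''[n]\to V[5n]$.

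If $U$ is scattered then so is $U^{(2)}$, since a path of pairs lifts to a pair of paths. The construction with $n=s$ therefore shows that $W^{(2)}$ is $(2N,s)$-colored whenever $W$ is $(N,5s)$-colored. Now apply the construction with $n=j$ to $V_1,\dots,V_k$.
\end{proof}

\subsection{The vanishing theorem}

\begin{Thm}\label{T:vanish}
Let $Y=(Y_{js})_{j,s\ge1}$ be a family of graphs over $X$. Suppose $Y_{js}$ is $(k,j;N_j,s)$-decomposable, where $k$ is constant and $N_j$ does not depend on $s$. Then every class in $\pi_nE(\B(Y))$ is sent to zero by some $\pr_{js}$.
\end{Thm}

\begin{proof}
For a sequence of categories or spectra we write $\prod'_m=\colim_{m_0}\prod_{m\ge m_0}$. There is a natural map $E(\prod'\cD_m)\to\prod'E(\cD_m)$, and on spectra $\prod'$ commutes with homotopy colimits over finite posets. We omit the indices $j$, $s$ from the subsets $V_i\subset W_i$ of $Y_{js}$.

\textit{Step 1.} For nonempty $I\subset\{1,\dots,k\}$, let $W_I^j$ be the family, indexed by $s$, of the induced subgraphs $\bigcap_{i\in I}W_i$ of $Y_{js}$. Put
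\[
H_j=\hocolim_I E(\B(W^j_I)).
\]
Let $\cV_i$ be the ideal of $Y$ generated by the union over $j,s$ of the sets $V_i$. The labels of an object of $\B(Y)_{\cV_I}$ lie in $\bigcap_{i\in I}V_i[r]$ for some $r$. A path of length at most $r'$ starting at such a label stays in $\bigcap_{i\in I}W_i$ once $j\ge r+r'$. So there are functors $\B(Y)_{\cV_I}\to\prod'_j\B(W_I^j)$, strictly natural in $I$. By Proposition \ref{P:exc} they give a map
\[
E(\B(Y))\simeq\hocolim_I E(\B(Y)_{\cV_I})\longrightarrow{\prod_j}' H_j,
\]
and this map commutes with forgetting the labels. Hence, for any class $a$ and all large $j$, the sequence $(\pr_{js}a)_s$ is in the image of $\pi_nH_j\to\prod_s\pi_nE(\cO)$. It remains to show that, for fixed $j$, the map $H_j\to\prod'_sE(\cO)$ is null.

\textit{Step 2.} Write $W_i$ as the union of sets $C_{ic}$, $1\le c\le N_j$, whose $s$-enlargements $U_{ic}$ in $W_i$ are scattered. Let $J$ be a nonempty set of pairs $(i,c)$, and let $I$ be its set of first coordinates. Let $\B_J\subset\B(W_I^j)$ be the full subcategory of objects for which there is an $r$, independent of $s$, such that for each $(i,c)\in J$ all labels are within distance $r$ of $C_{ic}$ in $W_i$. Each of these conditions defines an ideal of $W^j_I$.

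The sets $J$ lying over a given $I$ form a product of $|I|$ copies of the poset of nonempty subsets of $\{1,\dots,N_j\}$. Applying Proposition \ref{P:exc} once for each factor, we find that the homotopy colimit of the $E(\B_J)$ over this product is $E(\B(W^j_I))$. For the order by reverse inclusion, $J\mapsto I$ is a Grothendieck opfibration: transport to $I'\subset I$ discards the pairs with $i\notin I'$. Thus homotopy colimits can be computed fibrewise, and
\[
\hocolim_J E(\B_J)\simeq H_j .
\]

Let $U_J=\bigcap_{(i,c)\in J}U_{ic}$. This is a scattered graph depending on $s$. As in Step 1, paths of bounded length in $W_I^j$ starting at the labels of an object of $\B_J$ stay in $U_J$ for large $s$. So the forgetful functor factors, naturally in $J$, as
\[
\B_J\longrightarrow{\prod_s}'\cO[U_J]^\flat\longrightarrow{\prod_s}'\cO^\flat .
\]
Therefore $H_j\to\prod'_sE(\cO)$ factors through $\hocolim_J\prod'_sE(\cO[U_J])$, which is contractible by Lemma \ref{L:scattered}.
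\end{proof}

\section{The flow space of step paths}

This section is purely geometric. We fix an integer $\nu\ge1$, which serves as a speed limit.

\subsection{Step paths}

\begin{Def}
The \textit{flow space} $\Phi$ consists of the right continuous step functions $\gamma\colon\R\to X$ whose jumps in any open interval of length $1$ have total length at most $\nu$. A jump from $x$ to $y$ has length $d(x,y)$. The flow and the metric are
\[
\gamma_t(u)=\gamma(t+u),\qquad \rho(\gamma,\gamma')=\int_{\{u\,:\,\gamma(u)\ne\gamma'(u)\}}e^{-|u|}\,du .
\]
\end{Def}

A path has at most $\nu n$ jumps in a half-open interval of integer length $n$. We will use the following immediate properties.
\begin{itemize}
\item We have $\rho(\gamma_t,\gamma'_t)\le e^{|t|}\rho(\gamma,\gamma')$, and $\rho(\gamma_t,\gamma)\to0$ as $t\to0$, uniformly in $\gamma$.
\item If $\rho(\gamma,\gamma')\le1/2$ then the paths agree somewhere in $(0,1)$, and so $d(\gamma(0),\gamma'(0))\le2\nu$.
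\item For each $x$, the set of paths with $\gamma(0)=x$ is totally bounded.
\end{itemize}

\begin{Def}
For $\kappa>0$, let $\Phi_\kappa$ be the graph with vertex set $\Phi$ in which $\gamma$ and $\gamma'$ are adjacent if $\rho(\gamma,\gamma')\le\kappa$, or if $\gamma'=\gamma_t$ with $|t|\le1$. Edges of the second kind are \textit{flow edges}. The function $p(\gamma)=\gamma(0)$ makes $\Phi_\kappa$ a graph over $X$.
\end{Def}

If $\gamma'$ is within distance $n$ of $\gamma$ in $\Phi_\kappa$, then by induction
\begin{equation}\label{E:shadow}
\rho(\gamma',\gamma_t)\le ne^n\kappa\quad\text{for some }|t|\le n.
\end{equation}

\subsection{Random centers}

We want to assign nearby centers in $X$ to each path, continuously, so that few centers are used along a long stretch of any orbit.

Join two points of $X$ when their distance is at most $\nu$, and let $|x,y|$ denote the path metric of this graph. By bounded geometry there is $D\ge2$ such that its balls of integer radius $n$ have at most $D^n$ points. Fix a smooth function $w\ge0$ supported in $[0,1]$ with integral $1$. For an integer $L\ge8$ put $\eta=L^{-1/3}$ and
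\[
m_x(\gamma)=\frac1L\int w(u/L)\,|\gamma(u),x|\,du .
\]
This differs from $|\gamma(0),x|$ by at most $\nu L$; it is infinite if $x$ is not in the component containing $\gamma$. Given \textit{weights} $r\colon X\to[0,L]$, let
\[
F_x(\gamma)=r_x-m_x(\gamma),\qquad F(\gamma)=\max_xF_x(\gamma).
\]

\begin{Def}
A point $x$ is a \textit{contender} for $\gamma$ if $F_x(\gamma_t)>F(\gamma_t)-\eta$ for some $t\in[0,L]$.
\end{Def}

Taking $x=\gamma(0)$ shows that $F(\gamma)\ge-\nu L$. So $F_x(\gamma)\ge F(\gamma)-1$ implies $|\gamma(0),x|\le4\nu L$. Let $B_z$ be the ball of radius $5\nu L$ around $z$ in the graph metric. If $\gamma(0)=z$, it follows that all contenders for $\gamma$ lie in $B_z$ and are determined by the weights on $B_z$.

\begin{Lem}\label{L:weights}
Let $0<\delta<1$. For all large $L$ there are weights $r\colon X\to[0,L]$ such that every $\gamma\in\Phi$ has at most $\delta L$ contenders.
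\end{Lem}

\begin{proof}
Let $k=\lceil\delta L\rceil$. Call $z$ \textit{good} if every path with $\gamma(0)=z$ has fewer than $k$ contenders. This is a closed condition on $[0,L]^{B_z}$. Let the $r_x$ be independent random variables with density $\beta e^{-\beta r}$ on $[0,\infty)$, where $\beta=11\nu\log D$. We estimate the probability of the event
\[
\mathcal{E}_z:\quad r_x\le L\text{ for all }x\in B_z,\text{ and $z$ is not good}.
\]
The letter $C$ will denote various constants depending only on $\nu$, $D$ and $w$.

Suppose $\mathcal{E}_z$ occurs. Choose $\gamma$ with $\gamma(0)=z$ and a set $S$ of $k$ contenders for it. Let $t_1<\dots<t_n$ be the jump times of $\gamma$ in $(0,2L]$, so that $n\le2\nu L$, and let $z=x_0,\dots,x_n$ be the successive values. Put $\Theta(u)=\int_u^\infty w$. For $x\in B_z$ and $t\in[0,L]$,
\begin{equation}\label{E:m}
m_x(\gamma_t)=|z,x|+\sum_{i=1}^n\big(|x_i,x|-|x_{i-1},x|\big)\,\Theta\Big(\frac{t_i-t}{L}\Big),
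\end{equation}
and the coefficients in the sum lie in $[-1,1]$.

\textit{Step 1: the maximum.} As a function of $t$, the expression \eqref{E:m} has first derivative bounded by $C$ and second derivative bounded by $C/L$. So for a suitable constant $C$, the function $G(t)=F(\gamma_t)+Ct^2/L$ is convex on $[0,L]$, with values $O(L)$ and slopes $O(1)$.

Cut $[0,L]$ into $O(L^{2/3})$ intervals of length at most $L^{1/3}$, in the interior of each of which the slope of $G$ varies by at most $L^{-2/3}/2$. Take one supporting line at an interior point of each interval. Their maximum is within $\eta/2$ of $G$. Rounding their coefficients to multiples of $L^{-2}$ costs at most another $\eta/2$ for large $L$. Thus there is a set $\mathcal{H}$ of continuous functions on $[0,L]$, independent of $\gamma$ and $r$, with $|\mathcal{H}|\le L^{CL^{2/3}}\le e^{L}$, such that some $h\in\mathcal{H}$ satisfies
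\begin{equation}\label{E:h}
|F(\gamma_t)-h(t)|\le\eta\quad\text{for all }t\in[0,L].
\end{equation}

\textit{Step 2: the path.} Replace each $t_i$ by an integer $\hat t_i\in\{\lfloor t_i\rfloor,\lfloor t_i\rfloor+1\}$, and let $\hat m_x(t)$ be the right side of \eqref{E:m} after this replacement. Call the sequence of the $x_i$ and $\hat t_i$ a \textit{pattern}. For given $n$ there are at most $D^n$ choices for the $x_i$, at most $2^{n+2L}$ choices for the monotone sequence $\lfloor t_i\rfloor$, and $2^n$ roundings. So at most $e^{CL}$ patterns start at $z$. With $C_0=2\nu\max w$, every rounding satisfies
\begin{equation}\label{E:crude}
|\hat m_x(t)-m_x(\gamma_t)|\le C_0\quad\text{for all }x\in B_z,\ t\in[0,L].
\end{equation}

We claim that some rounding also satisfies
\begin{equation}\label{E:fine}
|\hat m_x(t)-m_x(\gamma_t)|\le\eta\quad\text{for all }x\in S,\ t\in[0,L].
\end{equation}
To see this, round the $t_i$ independently so that $\hat t_i$ has mean $t_i$. For fixed $x$ and $t$ the difference is a sum of $n$ independent terms. Each is bounded by $C/L$ and, by Taylor's formula, has mean $O(L^{-2})$. By Hoeffding's inequality the difference exceeds $\eta/2$ in absolute value with probability at most $2\exp(-L^{1/3}/C)$. For large $L$ these probabilities sum to less than $1$ over all $x\in S$ and all $t\in[0,L]\cap L^{-1}\Z$. Both functions are $C$-Lipschitz in $t$, and \eqref{E:fine} follows.

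\textit{Step 3: the probability.} For a pattern and a function $h\in\mathcal{H}$, put
\[
\theta_x=\min_{0\le t\le L}\big(h(t)+\hat m_x(t)\big),\qquad x\in B_z.
\]
We have $r_x\le F(\gamma_t)+m_x(\gamma_t)$ for all $x$ and $t$. For $x\in S$, the two sides differ by less than $\eta$ at some $t$. So \eqref{E:h}--\eqref{E:fine} give
\begin{equation}\label{E:event}
r_x\in[\theta_x-3\eta,\theta_x+2\eta]\ \text{ for }x\in S,\qquad r_x\le\theta_x+C_0+1\ \text{ for }x\in B_z\setminus S.
\end{equation}

Now fix the pattern and $h$, so that the numbers $\theta_x$ are not random. With $q=5\beta\eta\,e^{\beta(C_0+4)}$, the exponential law satisfies
\[
\Pr\big(r_x\in[\theta-3\eta,\theta+2\eta]\big)\le q\,\Pr(r_x>\theta+C_0+1)
\]
for every real $\theta$. By independence, for a fixed set $S$ the probability of \eqref{E:event} is at most
\[
q^k\,\Pr\big(\{x\in B_z\mid r_x>\theta_x+C_0+1\}=S\big).
\]
The events in this expression are disjoint for different $S$. So the probability that \eqref{E:event} holds for some $S$ of size $k$ is at most $q^k$. Summing over the patterns and over $\mathcal{H}$,
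\[
\Pr(\mathcal{E}_z)\le e^{CL}\big(CL^{-1/3}\big)^{\delta L}\le e^{-\beta L}
\]
for all large $L$, uniformly in $z$.

\textit{Step 4: all points at once.} The event $\mathcal{E}_z\cup\{r_z>L\}$ has probability at most $2D^{-11\nu L}$. It depends only on the weights in $B_z$, and this ball meets at most $D^{10\nu L}$ balls $B_{z'}$, itself included. For large $L$ we have $2eD^{-\nu L}\le1$, so by the Lov\'asz local lemma \cite[chapter 5]{AS} any finite set of these events can be avoided simultaneously. Hence for any finite subset of $X$ there are weights in $[0,L]^X$ making all its points good. The lemma follows by compactness of $[0,L]^X$.
\end{proof}

\begin{Prop}\label{P:centers}
For every $0<\delta<1$ there are numbers $L\ge8$ and $R$ and a uniformly equicontinuous family of functions $f_x\colon\Phi\to[0,1]$, $x\in X$, such that for every $\gamma$:
\begin{enumerate}
\item at most $\delta L$ points $x$ have $f_x(\gamma)>0$, and they all satisfy $d(x,\gamma(0))\le R/2$;
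\item there is an $x$ with $f_x(\gamma_t)=1$ for all $t\in[0,L]$.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $L$ and the weights from Lemma \ref{L:weights}, and put
\[
f_x(\gamma)=\max_{-L\le t\le0}\Big(1-\frac{F(\gamma_t)-F_x(\gamma_t)}{\eta}\Big)_+ .
\]
If $f_x(\gamma)>0$ then $x$ is a contender for $\gamma_{-L}$ and $|\gamma(0),x|\le 5\nu L$. This gives (1) with $R=10\nu^2L$. For (2), choose $x$ with $F_x(\gamma)=F(\gamma)$.

If $\rho(\gamma,\gamma')\le1/2$, then $|\gamma(u),\gamma'(u)|\le2\nu L$ on $[0,L]$. So $m_x(\gamma)$ and $m_x(\gamma')$ are both infinite or differ by at most $2\nu e^L(\max w)\rho(\gamma,\gamma')$. This bound does not depend on $x$, and equicontinuity follows.
\end{proof}

\subsection{Sparse markers}

A path which travels far must lose its centers. Since there are few centers, we can mark these losses by a sparse set of times. A center may fade arbitrarily slowly, so we look for losses on many time scales.

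\begin{Prop}\label{P:markers}
For every $\lambda>0$ there is an $R$ such that, for arbitrarily large $T$, there is a uniformly continuous function $\chi\colon\Phi\to[0,\infty)$ with the following properties for every $\gamma$:
\begin{enumerate}
\item $\chi(\gamma_t)$ vanishes for all $t$ in some closed subinterval of $[0,T]$ of length $\lambda$;
\item if $\chi(\gamma_t)<6$ for all $|t|\le2T$, then $\gamma([-T,T])$ has diameter at most $R$.
\end{enumerate}
\end{Prop}

\begin{proof}
Apply Proposition \ref{P:centers} with $\delta=1/(100(\lambda+2))$. Let $\tau_i=(L/4)(5/4)^i$ and $h_i=(3/4)2^{-i}$. Let $n\ge1$ be any integer for which $T=2\tau_n$ is at least $\lambda+2$. For $x\in X$ and $0\le i<n$ define
\[
g_{xi}(\gamma)=\Big(\min\Big\{h_i-f_x(\gamma),\ \min_{-4\tau_i\le u\le-\tau_i}f_x(\gamma_u)-h_i\Big\}\Big)_+ .
\]
Fix $\gamma$. Two times $u$ at which $g_{xi}(\gamma_u)>0$ are either less than $\tau_i$ apart or more than $4\tau_i$ apart. So these times fall into \textit{clusters} of diameter at most $\tau_i$, and points of different clusters are more than $4\tau_i$ apart. Each cluster has a positive mass and a barycenter with respect to the measure $g_{xi}(\gamma_u)\,du$. We call the barycenters \textit{markers of level $i$}.

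Define
\[
\chi_{xi}(\gamma)=\Big(\int_{-2\tau_i}^{2\tau_i}g_{xi}(\gamma_u)\,du-\Big|\int_{-2\tau_i}^{2\tau_i}u\,g_{xi}(\gamma_u)\,du\Big|\Big)_+ .
\]
The window $[t-2\tau_i,t+2\tau_i]$ meets at most one cluster. If $\chi_{xi}(\gamma_t)>0$, the part of that cluster inside the window has its barycenter less than $1$ from $t$. Then the whole cluster lies in the window, so $t$ is less than $1$ from a marker. Conversely, if $t$ is the barycenter of a cluster, then $\chi_{xi}(\gamma_t)$ is the mass of that cluster.

By equicontinuity there is $\mu>0$, independent of $\gamma$, $x$ and $i$, such that every cluster on which $g_{xi}$ reaches $2^{-i-2}$ has mass at least $\mu$. Put $\chi=(6/\mu)\sum_{x,i}\chi_{xi}$. The summands are uniformly equicontinuous, and the number of nonzero summands at any point is uniformly bounded. So $\chi$ is uniformly continuous.

(1) Suppose $x$ has a marker of level $i$ in $[t,t+\tau_i]$. Any time $u$ in its cluster lies in $[t-\tau_i,t+2\tau_i]$. Then $t-2\tau_i\in[u-4\tau_i,u-\tau_i]$, so $f_x(\gamma_{t-2\tau_i})>0$. This holds for at most $\delta L$ points $x$, and each contributes at most one such marker. So the number of markers in $[0,T]$ is at most
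\[
\sum_{i<n}\frac{2T}{\tau_i}\,\delta L\le40\,\delta T<\Big\lfloor\frac{T}{\lambda+2}\Big\rfloor .
\]
Hence some open subinterval of length $\lambda+2$ contains no marker, and $\chi(\gamma_t)$ vanishes on its middle part of length $\lambda$.

(2) Let $\gamma'=\gamma_{-T}$, and choose $x$ with $f_x(\gamma'_u)=1$ on $[0,L]=[0,4\tau_0]$. If $f_x(\gamma'_u)\ge2^{-n}$ on $[0,4\tau_n]=[0,2T]$, then $\gamma([-T,T])$ lies within $R/2$ of $x$ and we are done.

Otherwise there is an $i<n$ such that $f_x(\gamma'_u)\ge2^{-i}$ on $[0,4\tau_i]$, but $f_x(\gamma'_u)<2^{-i-1}$ for some $u\in(4\tau_i,5\tau_i]$. For this $u$ we have $[u-4\tau_i,u-\tau_i]\subset[0,4\tau_i]$, so $g_{xi}(\gamma'_u)\ge2^{-i-2}$. At the barycenter of the cluster of $u$, the function $\chi$ is at least $6$. In the time coordinate of $\gamma$ this barycenter lies in $[-2T,2T]$, contrary to the hypothesis.
\end{proof}

\subsection{Decomposition of the flow space}

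\begin{Thm}\label{T:decomp}
For every $j$ there is an $N$ such that, for every $s$, the graph $\Phi_\kappa$ is $(3,j;N,s)$-decomposable for some $\kappa>0$.
\end{Thm}

\begin{proof}
Take $R$ from Proposition \ref{P:markers} for $\lambda=4j+4$, and let $R'=R+4\nu$. By bounded geometry, $X$ can be colored with finitely many colors so that distinct points within distance $R'$ have different colors. Let $N$ be the number of colors.

Given $s$, choose $T\ge j+2s+1$ and $\chi$ as in Proposition \ref{P:markers}. The functions $\chi^{(r)}(\gamma)=\max_{|t|\le r}\chi(\gamma_t)$ are uniformly continuous. Put
\[
V_0=\{\chi^{(2T)}<6\},\qquad V_1=\{\chi^{(j+1)}\ge2\},\qquad V_2=\Phi\setminus(V_0\cup V_1),
\]
and let $W_i=V_i[j]$ in $\Phi_\kappa$. We claim that for small $\kappa$ there are functions $p_i\colon W_i\to X$, at bounded distance from $p$, such that
\begin{equation}\label{E:slow}
d(p_i(\gamma),p_i(\gamma'))\le R'\quad\text{whenever $\gamma,\gamma'$ are within distance $2s+1$ in $W_i$.}
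\end{equation}

Assume the claim, and let $C\subset W_i$ be the preimage under $p_i$ of a color class. To a vertex of the $s$-enlargement of $C$ in $W_i$, assign the value of $p_i$ at any vertex of $C$ within distance $s$. By \eqref{E:slow} and the choice of the coloring, this value is well defined and constant on connected components. It is also at bounded distance from $p$. So the enlargement is scattered, and $W_i$ is $(N,s)$-colored. It remains to prove the claim.

For $i=0$ take $p_0=p$. The paths $\gamma$ and $\gamma'$ in \eqref{E:slow} are both within distance $j+2s+1\le T$ of one path $\gamma''\in V_0$. For small $\kappa$, \eqref{E:shadow} shows that $\gamma(0)$ and $\gamma'(0)$ are within $2\nu$ of $\gamma''([-T,T])$. This set has diameter at most $R$, which proves \eqref{E:slow}.

For $i=1,2$ and small $\kappa$, \eqref{E:shadow} and uniform continuity give
\[
\chi^{(2j+1)}\ge1\ \text{ on }W_1,\qquad\chi^{(1)}\le3\ \text{ and }\ \chi^{(2T+j)}\ge5\ \text{ on }W_2.
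\]
Consider the uniformly continuous functions
\[
b_1=(1-\chi^{(2j+2)})_+,\qquad b_2=(\chi-3)_++(5-\chi^{(3T)})_+ .
\]
Then $b_i(\gamma_t)=0$ for $\gamma\in W_i$ and $|t|\le1$.

On the other hand, every $\gamma\in\Phi$ has $b_i(\gamma_t)\ge1$ for some $t\in[0,6T]$. For $b_1$ this is Proposition \ref{P:markers}(1). For $b_2$, either $\chi(\gamma_t)\ge4$ for some $t\in[0,6T]$, or $\chi^{(3T)}(\gamma_{3T})<4$. So the integrand in
\[
\sigma_i(\gamma)=\int_0^\infty\Big(1-\max_{0\le t\le u}b_i(\gamma_t)\Big)_+du
\]
vanishes for $u\ge6T$, and $\sigma_i\colon\Phi\to[0,6T]$ is uniformly continuous. For $\gamma\in W_i$ and $0\le t\le1$ we have $\sigma_i(\gamma)=t+\sigma_i(\gamma_t)$.

Thus $Q_i(\gamma)=\gamma_{\sigma_i(\gamma)}$ is a uniformly continuous self-map of $\Phi$, defined independently of $\kappa$, which takes the same value at the two ends of any flow edge in $W_i$. For small $\kappa$, the paths in \eqref{E:slow} therefore satisfy $\rho(Q_i\gamma,Q_i\gamma')\le1/2$. So $p_i=p\circ Q_i$ satisfies \eqref{E:slow}. It is at bounded distance from $p$ because $\sigma_i\le6T$.
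\end{proof}

\section{Transfers}

\subsection{Spaces of finite paths}

\begin{Def}
Let $\Pi(x,y)\subset[0,\infty)\times\Phi$ be the space of pairs $\alpha=(\ell,\gamma)$ such that $\gamma=y$ on $(-\infty,1)$ and $\gamma=x$ on $[\ell,\infty)$. If $\omega$ is a path equal to $x$ on $[0,1)$, the \textit{concatenation} $\alpha\omega$ equals $\gamma(t)$ for $t<\ell$ and $\omega(t-\ell)$ for $t\ge\ell$.
\end{Def}

The jumps of the two parts of $\alpha\omega$ are at least one unit of time apart, so concatenation respects the speed limit. Adding the lengths $\ell$, we obtain a topological category $\Pi$ with object set $X$. For an integer $c\ge1$, let $\Pi^c(x,y)$ be the subspace where $\ell\le c$. We add the subscript $\nu$ when the speed limit varies.

\begin{Lem}\label{L:Pi}
The space $\Pi^c_\nu(x,y)$ is nonempty if $d(x,y)\le\nu$ and empty if $d(x,y)>\nu c$. When it is nonempty, its inclusion in $\Pi^c_{\nu(c+1)}(x,y)$ is null-homotopic.
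\end{Lem}

\begin{proof}
The first statement is clear. For the second, increase $\ell$ to $c$. Then replace $\gamma$ by the constant $y$ on $(-\infty,u)$, letting $u$ run from $1$ to $c$. This introduces at most one new jump, of length at most $\nu c$.
\end{proof}

Given $0<\kappa\le1$, choose an integer $\Lambda$ with $4e^{1-\Lambda/2}\le\kappa$. Let $\Omega_x$ be the space of restrictions to $[0,\Lambda)$ of those paths in $\Phi$ which equal $x$ on $(-\infty,1)$. The distance between two of them is the measure of the set where they differ. Concatenation followed by restriction is a continuous, strictly associative action $\Pi(x,y)\times\Omega_x\to\Omega_y$.

For a step path $\omega$ on an interval of length $\Lambda$, let $\bar\omega\in\Phi$ be obtained by extending $\omega$ by its first and last values and moving the midpoint of the interval to time $0$. If $\omega\in\Omega_x$ then $d(x,p(\bar\omega))\le\nu\Lambda$.

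\begin{Lem}\label{L:Omega}
The spaces $\Omega_x$ have the following properties.
\begin{enumerate}
\item $\Omega_x$ is a compact contractible polyhedron.
\item If $\omega$ and $\omega'$ are within $\kappa/2$ in $\Omega_x$, then $\bar\omega$ and $\bar\omega'$ are within distance $1$ in $\Phi_\kappa$.
\item If $\alpha\in\Pi^c(x,y)$ and $\omega\in\Omega_x$, then $\overline{\alpha\omega}$ and $\bar\omega$ are within distance $2c$ in $\Phi_\kappa$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Acting by the constant paths of lengths $\ell\in[0,\Lambda]$ contracts $\Omega_x$.

There are finitely many possible sequences of successive values $x=x_0,\dots,x_n$, since $n\le\nu\Lambda$. For each of them consider the compact polytope of jump times $1\le t_1\le\dots\le t_n\le\Lambda$ satisfying $t_l-t_i\ge1$ whenever $\sum_{m=i}^ld(x_{m-1},x_m)>\nu$. By the triangle inequality every point of it defines an element of $\Omega_x$, and $\Omega_x$ is the union of the continuous images of these polytopes.

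Consider the moments $\int_{\omega^{-1}(y)}t^m\,dt$ for $d(x,y)\le\nu\Lambda$ and $0\le m\le2\nu\Lambda$. They are continuous on $\Omega_x$ and polynomial on each polytope. They separate points, because a nonzero step function with at most $2\nu\Lambda$ sign changes is not orthogonal to all polynomials of degree at most $2\nu\Lambda$. So $\Omega_x$ is homeomorphic to a compact semialgebraic set, and such sets are triangulable \cite{BCR}.

(2) We have $\rho(\bar\omega,\bar\omega')\le\kappa/2+2e^{-\Lambda/2}\le\kappa$.

(3) Consider the concatenation on $[0,\ell+\Lambda)$, before it is truncated. For $0\le t\le\ell$ let $\omega^t$ be its restriction to $[t,t+\Lambda)$. If $|t-t'|\le1$, then $\overline{\omega^{t'}}$ agrees with the shift of $\overline{\omega^t}$ by $t'-t$ on $(1-\Lambda/2,\Lambda/2-1)$. So $\overline{\omega^t}$ and $\overline{\omega^{t'}}$ are within distance $2$ in $\Phi_\kappa$. The values $t=0$ and $t=\ell$ give the two paths in the statement.
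\end{proof}

Let $S_*$ denote normalized singular chains. The \textit{label} of a singular simplex in $\Omega_x$ is the set of all $\bar\omega$ with $\omega$ in its image. When labels are sets, we say that a map has propagation at most $r$ if each nonzero entry goes from a label $V$ to a label contained in $V[r]$. For one-point labels this is the earlier notion. The differential of $S_*(\Omega_x)$ has propagation $0$. A chain in $\Pi^c(x,y)$ acts through the shuffle product as a map $S_*(\Omega_x)\to S_*(\Omega_y)$, and by Lemma \ref{L:Omega}(3) this map has propagation at most $2c$.

Triangulate $\Omega_x$ with simplices of diameter at most $\kappa/2$. Let $C_x$ be the simplicial chain complex, and label each simplex by $\bar\omega$ for one of its vertices $\omega$. The labels of all faces of a simplex are within distance $1$ of its own label.

\begin{Lem}\label{L:simp}
There is an augmentation preserving chain equivalence $C_x\simeq S_*(\Omega_x)$ in which both maps and both homotopies have propagation at most $1$.
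\end{Lem}

\begin{proof}
Order the vertices. For every subcomplex of $\Omega_x$, the inclusion of simplicial chains in singular chains is a homology isomorphism. Each simplex, simplicial or singular, lies in a smallest subcomplex. So both sides are complexes of free diagrams over the poset of subcomplexes, and the inverse and the homotopies can be chosen to preserve all subcomplexes. Now apply Lemma \ref{L:Omega}(2).
\end{proof}

None of these propagation bounds depends on $\kappa$, $x$ or $y$. This is why the transfers below take values in the categories $\B(Y)$.

\subsection{The transfer in \textit{K}-theory}

\begin{Def}
Let $\cO^\nu$ be the dg category with the same objects as $\cO$ and with morphism complexes
\[
\Hom_{\cO^\nu}(M,N)=\colim_c\prod_{x,y}\Hom_{\cO}(M_x,N_y)\otimes S_*(\Pi^c_\nu(x,y)).
\]
Composition is matrix multiplication combined with the shuffle product. The sums involved are finite by Lemma \ref{L:Pi}.
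\end{Def}

By \eqref{E:hom}, the augmentations of the singular complexes give dg functors $\cO^\nu\to\cO$.

\begin{Lem}\label{L:resolve}
The functor $\colim_\nu\cO^\nu\to\cO$ is a quasi-equivalence. So every class in $K_n(\cO)$ comes from $K_n(\cO^\nu)$ for some $\nu$.
\end{Lem}

\begin{proof}
The functor is surjective on $H_0$ of the morphism complexes by \eqref{E:hom} and the first part of Lemma \ref{L:Pi}. By the second part, each map $S_*(\Pi^c_\nu(x,y))\to S_*(\Pi^c_{\nu(c+1)}(x,y))$ is chain homotopic to a map factoring through the augmentation. This property survives tensor products and the product over $x,y$. So a cycle with zero image in $\cO$ becomes a boundary in the colimit.
\end{proof}

\begin{Prop}\label{P:trK}
Suppose $a\in K_n(\cO)$ comes from $\cO^\nu$, and let $Y=(\Phi_{\kappa_\iota})$ for any family of numbers $0<\kappa_\iota\le1$. There is a class $\tilde a\in K_n(\B(Y))$ with $\pr_\iota\tilde a=a$ for all $\iota$.
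\end{Prop}

\begin{proof}
Let $\widehat{\cA}$ be the category of formal direct sums of objects of $\cA$, of a fixed sufficiently large size, with column finite matrices as morphisms. Let $\widehat{\cO}=\cO(X,\widehat{\cA})$. Let $\widehat{\B}$ be the dg category of families of complexes in $\widehat{\cO}$ whose cells, now possibly infinite in number at each point, are labelled by nonempty subsets of $Y_\iota$. Differentials and morphisms are required to have uniformly bounded propagation. Then $\B(Y)$ is a full subcategory of $\widehat{\B}$.

For an object $M$ of $\cO$, let $\tr(M)_\iota$ be the complex whose part over $x$ is $M_x\otimes S_*(\Omega_x)$, where $\Omega_x$ is formed using $\kappa_\iota$. Its cells are labelled by means of the singular simplices. An element $f\otimes\sigma$ of $\Hom_{\cO}(M_x,N_y)\otimes S_*(\Pi^c(x,y))$ acts by $f$ on the first factor and by $\sigma$ on the second. The resulting block matrices are morphisms in $\widehat{\cO}$ by \eqref{E:hom}, and they have propagation at most $2c$ for all $\iota$. The shuffle product is associative and unital, so we have a dg functor $\tr\colon\cO^\nu\to\widehat{\B}$.

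By Lemma \ref{L:simp}, $\tr(M)$ is homotopy equivalent in $\widehat{\B}$ to the object of $\B(Y)$ with parts $M_x\otimes C_x$. So $\tr$ takes values in the closure of $\B(Y)$ under homotopy equivalence, which has the same $K$-theory as $\B(Y)$. Let $\tilde a$ be the image under $\tr$ of a lift of $a$.

Since $\Omega_x$ is contractible, the augmentations $S_*(\Omega_x)\to\Z$ give a natural homotopy equivalence from $\pr_\iota\circ\tr$ to the functor $\cO^\nu\to\cO$, both viewed as functors to complexes in $\widehat{\cO}$ that are homotopy equivalent to objects of $\Ch(\cO)$. Hence $\pr_\iota\tilde a=a$.
\end{proof}

\begin{proof}[Proof of the Main Theorem in $K$-theory]
Let $a\in K_n(\cO)$ for any $n\in\Z$, and choose $\nu$ by Lemma \ref{L:resolve}. By Theorem \ref{T:decomp} there are small numbers $\kappa_{js}$ such that $Y_{js}=\Phi_{\kappa_{js}}$ is $(3,j;N_j,s)$-decomposable. Proposition \ref{P:trK} gives a class $\tilde a$ with $\pr_{js}\tilde a=a$ for all $j,s$. By Theorem \ref{T:vanish}, $a=0$. So $\Knc(\cO)$ is contractible, and $A_X$ is an equivalence by Theorem \ref{T:facts}(1).
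\end{proof}

\subsection{The transfer in \textit{L}-theory}

We now know that $\cO$ has trivial $K$-theory, so $\Lnc_*(\cO)=L^h_*(\cO)$. A class of even degree $2m$ is therefore represented by a nonsingular $\varepsilon$-quadratic form, where $\varepsilon=(-1)^m$. This is a morphism $\psi\colon M\to M^*$ such that $\varphi=\psi+\varepsilon\psi^*$ is invertible.

\begin{Prop}\label{P:trL}
Suppose $a\in\Lnc_{2m}(\cO)$ is represented by $(M,\psi)$, where $\psi$ and $\varphi^{-1}$ are bounded in $X$ by $\nu/2$. For any family of numbers $0<\kappa_\iota\le1$ let $Y=(\Phi_{\kappa_\iota}^{(2)})$, where the pairs are formed with $b=2\nu\Lambda_\iota$. There is a class $\tilde a\in\Lnc_{2m}(\B(Y))$ with $\pr_\iota\tilde a=a$ for all $\iota$.
\end{Prop}

\begin{proof}
We suppress $\iota$, and call a map \textit{controlled} if its propagation is bounded independently of $\iota$ and of the points of $X$ involved.

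\textit{Step 1: a complex with a form.} For $0<d(x,y)\le\nu$, the path in $\Pi^1(x,y)$ with a single jump gives, through Lemma \ref{L:simp}, a controlled augmentation preserving chain map $g_{yx}\colon C_x\to C_y$. Let $g_{xx}=1$. If $d(x,y)$ and $d(y,z)$ are at most $\nu/2$, then sliding the two jumps together in $\Pi^2(x,z)$ and shortening the path gives a controlled homotopy $g_{zy}g_{yx}\simeq g_{zx}$.

The complex $\End(C_x)$ has a basis of elementary matrices. Label each one by the unordered pair formed by the labels of its two simplices. The supertrace pairing $\langle u,u'\rangle=\str(uu')$ identifies $\End(C_x)$ with its dual complex. This identification preserves labels and is symmetric in degree $0$. The chain maps
\[
G_{yx}\colon\End(C_x)\longrightarrow\End(C_y),\qquad G_{yx}(u)=g_{yx}\,u\,g_{xy},
\]
are controlled and satisfy $\langle G_{yx}u,u'\rangle=\langle u,G_{xy}u'\rangle$. There are controlled homotopies $G_{zy}G_{yx}\simeq G_{zx}$.

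Let $P$ be the complex with parts $M_x\otimes\End(C_x)$ and differential $\partial$. It is a complex in the additive category $\B(Y)$, possibly an unbounded one. For a morphism $f$ of $\cO$ bounded by $\nu$, put $\tr(f)=(f_{yx}\otimes G_{yx})$. Then $\tr(1)=1$, and there is a controlled homotopy $\tr(f')\tr(f)\simeq\tr(f'f)$ when $f$ and $f'$ are bounded by $\nu/2$. By means of the pairing we regard $\Psi=\tr(\psi)$ and $\tr(\varphi)$ as chain maps from $P$ to its dual. The second is a chain equivalence in $\B(Y)$, with inverse $\tr(\varphi^{-1})$. In degree $0$ it equals $\Psi_0+\varepsilon\Psi_0^*$.

\textit{Step 2: a form.} We use a version of Ranicki's instant surgery obstruction \cite{Ra1}. On $N=P_0\oplus P_{-1}^*$ put
\[
\theta=\begin{pmatrix}\Psi_0&0\\ \partial&0\end{pmatrix}\colon N\longrightarrow N^*,\qquad\zeta=\theta+\varepsilon\theta^* .
\]
Up to signs on the summands, $\zeta$ is one of the differentials in the mapping cone of $\tr(\varphi)$. The cone is contractible, so there is a morphism $\xi$ in $\B(Y)$ with $\zeta\xi\zeta=\zeta$.

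Then $e=\xi\zeta$ is an idempotent and $e^*=\varepsilon\zeta\xi^*$. We have $e^*\zeta e=\zeta$, as well as
\[
(e\xi e^*)\zeta=e,\qquad\zeta(e\xi e^*)=e^* .
\]
So $e^*\theta e$ is a nonsingular $\varepsilon$-quadratic form on the object $(N,e)$ of the idempotent completion of $\B(Y)$. Let $\tilde a$ be its class.

\textit{Step 3: its projections.} Fix $\iota$ and forget the labels. Since $\Omega_x$ is contractible, $\End(C_x)$ is the direct sum of $\Z\cdot1$ and a contractible finite free complex. So in $\cO$ we have
\[
P_0=M\oplus B\oplus Q,\qquad P_{-1}=Q\oplus Q',
\]
where $B$ consists of the boundaries and $\partial$ is the projection onto $Q$ followed by its inclusion.

The restriction of $\theta$ to $Q\oplus Q^*$ is nonsingular with lagrangian $Q^*$, so it is hyperbolic and splits off. Its orthogonal complement is isometric to $M\oplus B\oplus Q'^*$, with the form given by $\Psi_0$ on $M\oplus B$ and by zero on $Q'^*$. Since $\Psi$ is a chain map, $\Psi_0$ pairs boundaries trivially with cycles, in either order. On $M$ its entries are $\psi_{yx}\str(g_{yx}g_{xy})$, and $\str(g_{yx}g_{xy})=1$ by the Hopf trace formula.

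Thus $(N,\theta)$ is the orthogonal sum of $(M,\psi)$, a hyperbolic form, and a zero form. The last summand is the kernel of $\zeta$, which is also the kernel of $e$. So $(N,e)$ projects isometrically onto the sum of the first two summands, and $\pr_\iota\tilde a=a$.
\end{proof}

\begin{proof}[Proof of the Main Theorem in $L$-theory]
Let $a\in\Lnc_{2m}(\cO)$, and choose $\nu$ as in Proposition \ref{P:trL}. By Theorem \ref{T:decomp} and Lemma \ref{L:pairs} there are small numbers $\kappa_{js}$ such that $\Phi^{(2)}_{\kappa_{js}}$ is $(6,j;N_j,s)$-decomposable. Proposition \ref{P:trL} and Theorem \ref{T:vanish} give $a=0$. So the even $L$-groups of the obstruction category vanish for every space of bounded geometry.

We apply this to $X\times\Z$. Let $\cO_+$ and $\cO_-$ be the full subcategories of $\cO(X\times\Z,\cA)$ of objects lying over $X\times[-r,\infty)$, respectively $X\times(-\infty,r]$, for some $r$. These spaces are flasque, so both sides of their coarse assembly maps vanish \cite{PW,BE}. Hence $\Lnc(\cO_\pm)$ is contractible. As in Proposition \ref{P:exc}, the Karoubi filtrations by supports give a Mayer--Vietoris sequence, and so
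\[
\Lnc_{2m-1}(\cO_+\cap\cO_-)\cong\Lnc_{2m}(\cO(X\times\Z,\cA))=0.
\]
The inclusion of $X\times0$ and the projection to $X$ make $\cO(X,\cA)$ a retract of $\cO_+\cap\cO_-$. Therefore its odd $L$-groups vanish as well.
\end{proof}

\section{Applications}

\subsection{Fibred control}

For a proper metric space $Z$ and a ring $R$, the $K$-theory with fibred control $K_X(Z)$ is the $K$-theory of the iterated category $\cC(X,\cC(Z,R))$; see \cite[section 2.1]{CG2}.

\begin{Cor}
For every $X$ of bounded geometry and all $Z$ and $R$,
\[
\Knc_X(Z)\simeq\colim_e\hlf\big(P_eX;\Knc(Z,R)\big).
\]
\end{Cor}

\begin{proof}
Take $\cA=\cC(Z,R)$ in the Main Theorem.
\end{proof}

\subsection{Bounded rigidity}

A metric space is \textit{uniformly contractible} if for each $r$ there is an $r'$ such that every ball of radius $r$ contracts inside the concentric ball of radius $r'$.

\begin{Cor}\label{C:rigid}
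Let $M$ be an $n$-manifold which is either the universal cover of a closed aspherical manifold, or a uniformly contractible complete Riemannian manifold with bounded curvature and positive injectivity radius. Then $E(\cC(M,\cA))\simeq\Sigma^nE(\cA)$.

If $n\ge5$, every bounded homotopy equivalence from a manifold to $M$ is boundedly homotopic to a homeomorphism. In particular, closed aspherical manifolds of dimension at least five with quasi-isometric fundamental groups have homeomorphic universal covers.
\end{Cor}

\begin{proof}
The deduction is standard, cf.\ \cite[section 4]{GTY}. A net $X\subset M$ has bounded geometry. By uniform contractibility the source of $A_X$ is $\hlf(M;E(\cA))$, see \cite{HR}, and this is $\Sigma^nE(\cA)$ by Poincar\'e duality. So the Main Theorem gives the first statement.

With integer coefficients we get $K_i(\cC(M,\Z))=K_{i-n}(\Z)=0$ for $i\le1$. Hence bounded $h$-cobordisms on $M$ are products and the decorations in $L$-theory are immaterial. In the bounded surgery exact sequence of Ferry and Pedersen \cite{FP},
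\[
L_{n+1}(\cC(M,\Z))\longrightarrow\mathcal{S}^{b}(M)\longrightarrow[M,G/\mathit{Top}],
\]
the left term is $L_1(\Z)=0$, and the right term is a point because $M$ is contractible. So the bounded structure set $\mathcal{S}^b(M)$ is a point. For the last statement, a quasi-isometry between the two universal covers is at bounded distance from a bounded homotopy equivalence, again by uniform contractibility.
\end{proof}

\begin{Rem}
The descent argument of \cite{C1}, in the form given in \cite[section 7]{RTY}, uses decomposition complexity only through the vanishing of $\Knc(\cO)$. It therefore now applies to every group with a finite classifying space, and shows that its $K$-theoretic assembly map is split injective.
\end{Rem}

\section{Conclusion}

Excision theorems compute the bounded $K$-theory of a space which can be cut into simple pieces. This paper shows that it is enough to cut a space of paths lying over it, and that bounded geometry alone makes this possible. So the non-equivariant assembly problem in $K$-theory and $L$-theory needs no hypothesis on dimension, curvature or amenability. The transfers control the supports of matrices and give no bound on operator norms, which is why the argument does not apply to Roe algebras.

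We have made no claim about the bounded $G$-theory of \cite{CG2}. Our transfer uses the splitting of a geometric module into its parts $M_x$, and a filtered module need not have such a splitting. For a regular Noetherian ring, where the two assembly maps have the same source, the Main Theorem reduces the $G$-theoretic assembly problem for $X$ to the question of whether the Cartan map $\Knc(X,R)\to G^{-\infty}(X,R)$ is an equivalence.

\end{document}
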